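\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{Thin sheets with a negative disclination buckle into optimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Inserting a wedge into a thin elastic disk creates a negative disclination. In 1988, Seung and Nelson predicted that the sheet then buckles into a saddle-shaped cone, and computed the energy of that cone. We prove this prediction with no assumption on the form of the deformation. For every cone angle, the minimal energy of a geometrically nonlinear plate of thickness $h$ is $h^2(\Lambda\log\frac1h+c+o(1))$, where $\Lambda$ is the least bending energy of a closed spherical curve whose length is the cone angle. If $\Lambda>0$, minimizers subconverge to cones over optimal curves, and for wedges of up to $60^\circ$ these are two-fold saddles. We also obtain the sharp prefactor in the von K\'arm\'an model and in three-dimensional nonlinear elasticity.
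\end{abstract}

\maketitle

\section{Introduction}

A disclination is made by cutting a thin elastic disk along a radius, removing or inserting a wedge, and gluing the edges. Intrinsically, the result is a flat cone. Let $L>0$ be its total angle and $\T=\R/L\Z$. A sheet of thickness $h$, with a core of radius $h$ removed, is described by
\[
M_h=(h,1)\times\T,\qquad g=\mathrm{d}r^2+r^2\,\mathrm{d}s^2 .
\]
The energy of a deformation $y\in H^2(M_h,\R^3)$ is the sum of a stretching term and a bending term,
\begin{equation}\label{eq:energy}
I_h(y)=\int_{M_h}\bigl(|\mathrm{d}y\cdot\mathrm{d}y-g|^2+h^2|\nabla^2y|^2\bigr)\dif A ,
\end{equation}
where the norms, the Hessian and the area are those of $g$. No boundary conditions are imposed. The disclination is \emph{positive} if $L<2\pi$ and \emph{negative} if $L>2\pi$. The basic negative example is a heptagon in a hexagonal lattice, for which $L=7\pi/3$.

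Call a closed curve $\gamma\in H^2(\T,\R^3)$ \emph{admissible} if $|\gamma|=|\gamma'|=1$. Then $\gamma''+\gamma=\kappa\,\gamma\times\gamma'$, where $\kappa$ is the geodesic curvature. Set
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda(L)=\min\Bigl\{\int_\T\kappa^2\dif s:\ \gamma\text{ admissible}\Bigr\},
\end{equation}
and call the minimizers \emph{optimal curves}. The cone $y=r\gamma(s)$ over an optimal curve is unstretched and has energy $\Lambda h^2\log\frac1h$. For $L\in2\pi\Z$ this energy is zero, so we assume throughout that $L\notin2\pi\Z$.

For a positive disclination the optimal cone is circular. For a negative one, rotational symmetry is lost. Seung and Nelson \cite{SN} found a saddle-shaped cone in the von K\'arm\'an approximation, and supported it by simulations. For a wedge of angle $\alpha$ it has prefactor $6\alpha$ in our normalization, three times that of a positive disclination of the same size. M\"uller, Ben Amar and Guven \cite{MBG} constructed the corresponding \emph{excess cones} of the nonlinear theory. Both computations assume that the sheet is conical, which leaves the following problem.

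\begin{question}
For $L>2\pi$, is the best cone asymptotically optimal among all deformations? Do minimizers of $I_h$ become conical as $h\to0$?
\end{question}

The method that works for positive disclinations applies the isoperimetric inequality to the Gauss image of each circle $\{r=\mathrm{const}\}$. For $L=2\pi+\alpha$ it yields only $2\alpha+O(\alpha^2)$, a third of the predicted value. The missing energy comes from the compatibility between different circles.

\subsection{Main result}
Both questions have a positive answer, for every angle.

\begin{thm}\label{thm:main}
There is a constant $c_L\in(-\infty,0]$ such that
\[
\min I_h=h^2\Bigl(\Lambda(L)\log\frac1h+c_L+o(1)\Bigr)\qquad\text{as }h\to0 .
\]
Moreover, suppose that $h_j\to0$ and $I_{h_j}(y_j)\le\min I_{h_j}+O(h_j^2)$. Then the stretching energy of $y_j$ is $O(h_j^2)$. Up to translations and a subsequence, $y_j\rightharpoonup r\gamma_*(s)$ in $H^2(M_\delta)$ for every $\delta>0$, where $\gamma_*$ is an optimal curve.
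\end{thm}

In a range that includes the heptagonal defect, we can identify the limit as the predicted saddle.

\begin{thm}\label{thm:saddle}
If $2\pi<L\le7\pi/3$, every optimal curve is embedded, and its geodesic curvature is a Jacobi $\operatorname{cn}$ function with exactly two periods on $\T$. Moreover, $\Lambda(2\pi+\alpha)=6\alpha+O(\alpha^2)$ as $\alpha\searrow0$.
\end{thm}

The leading term persists in three-dimensional elasticity. Let $W:\R^{3\times3}\to[0,\infty)$ be continuous, of class $C^2$ near $\mathrm{SO}(3)$, and invariant under left and right multiplication by rotations. Assume that $W(\Id)=0$ and $W\ge c\operatorname{dist}^2(\cdot,\mathrm{SO}(3))$ for some $c>0$. Define the Lam\'e constants by $D^2W(\Id)(F,F)=2\mu|\operatorname{sym}F|^2+\lambda(\operatorname{tr}F)^2$. We give $M_h\times(-\frac h2,\frac h2)$ the product metric and write differentials in oriented orthonormal frames.

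\begin{cor}\label{cor:3d}
With $D=\frac{\mu(\mu+\lambda)}{6(2\mu+\lambda)}$, we have
\[
\inf_{u\in H^1}\int_{M_h\times(-\frac h2,\frac h2)}W(\mathrm{d}u)=\bigl(D\Lambda(L)+o(1)\bigr)\,h^3\log\frac1h .
\]
\end{cor}

\begin{remark}
As usual, these models allow self-intersections. In the range of Theorem~\ref{thm:saddle} the optimal cones are embedded, so requiring $y$ to be injective changes $\min I_h$ by at most $O(h^2)$. We do not compute $c_L$, and we do not claim that optimal curves are unique up to symmetries.
\end{remark}

\subsection{Previous work}
Positive disclinations were studied under rotational symmetry by M\"uller and Olbermann \cite{MO1}. Olbermann \cite{O1,O2} removed the symmetry assumption. In plate models closely related to \eqref{eq:energy}, he found the minimal energy up to an error of order $h^2\log\log\frac1h$ and proved convergence to the circular cone. Recently, Kupferman, Maor and Padilla-Garza \cite{KMP} obtained scaling laws for disclinations of either sign in a three-dimensional model. The asymmetry between the two signs is also under study in the physics of two-dimensional crystals \cite{YKY}. We know of no earlier proof that identifies the prefactor, or the shape of minimizers, for a negative disclination.

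A related problem concerns a flat disk whose boundary is held on a cone. When the center is pinned, it was analyzed by Brandman, Kohn and Nguyen \cite{BKN}, and the sharp prefactor was found in \cite{MO2}. Both papers exploit the near inextensibility of radial segments, as we do. For clamped cones with a free center, Conti and Dondl \cite{CD} have proved a logarithmic lower bound, without the sharp prefactor. In those problems the cone is given by the boundary data, while here the energy has to select it.

\subsection{Structure of the proof}
Our starting point is the idea that Gaia, Li and Orriols \cite{GLO} use to prove that the Schoen--Wolfson cones minimize area among Lagrangian disks. They add to the Dirichlet energy the quadratic Lagrangian constraint, weighted by the Green's function $G=-\log r$. Each component then carries the functional
\[
E_G(w)=\int\tfrac12|Dw|^2+G\det Dw ,
\]
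which had appeared earlier in \cite{GOR}. Fourier series on the cylinder diagonalize it and give a sharp bound.

The isometry constraint is also quadratic, and a multiplier for it is a stress field. We use the stress $3D^2G$. For a height function $v$ with compact support away from the origin, an integration by parts gives
\[
\int|D^2v|^2+3D^2G:Dv\otimes Dv=2E_{3G}(Dv).
\]
Although $E_{3G}$ is unbounded below on general maps, it is nonnegative on gradients. Indeed, the $k$-th mode of $v/r$ has weight $(k^2-1)(k^2-4)$, which vanishes exactly on tilts and saddles. In Section~\ref{s:fourier} this solves the von K\'arm\'an problem, and a similar stress solves the nonlinear problem in codimension at least two.

In $\R^3$ this bound is sharp only to first order in $\alpha$. As in \cite{GLO}, the multiplier must then depend on the competitor. We achieve this in Section~\ref{s:curves} by exact penalization, a standard device in constrained optimization. The price is a large negative multiple of $|r\partial_r(y/r)|^2$. In Section~\ref{s:blowup} we use developability and a linearization to show that this term is of lower order. The resulting estimate at a single scale is stated in Section~\ref{s:reduction}, where we deduce Theorem~\ref{thm:main} from it.

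\section{Fourier series and the von K\'arm\'an model}\label{s:fourier}

Put $T=\log\frac1h$, $r=he^t$ and $y=r\gamma(t,s)$, so that $\gamma$ is defined on $(0,T)\times\T$. We assume $T\ge1$. Dots and primes denote derivatives in $t$ and $s$, and $\|\cdot\|$ is the norm of $L^2(\T)$. Constants $C$ may depend on $L$, but never on $T$.

In the polar orthonormal frame, the strain $S=\mathrm{d}y\cdot\mathrm{d}y-g$ has entries
\begin{equation}\label{eq:strain}
S_{11}=|\gamma+\dot\gamma|^2-1,\qquad S_{12}=(\gamma+\dot\gamma)\cdot\gamma',\qquad S_{22}=|\gamma'|^2-1 .
\end{equation}
We have $h^{-2}I_h(y)=\I(\gamma;0,T)$, where
\begin{equation}\label{eq:cyl}
\I(\gamma;t_1,t_2)=\int_{t_1}^{t_2}\!\!\int_\T e^{2t}|S|^2+|\dot\gamma+\ddot\gamma|^2+2|\dot\gamma'|^2+|\gamma''+\gamma+\dot\gamma|^2 \dif s\dif t .
\end{equation}

We begin with the small-slope version of this energy. For $\alpha>0$, $A_h=\{h<|x|<1\}\subset\R^2$, $u\in H^1(A_h,\R^2)$ and $v\in H^2(A_h)$, it is
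\[
I_h^{\mathrm{vK}}(u,v)=\int_{A_h}\Bigl|Du+Du^{\mathsf T}+Dv\otimes Dv-\frac\alpha\pi e_\theta\otimes e_\theta\Bigr|^2+h^2|D^2v|^2 .
\]

\begin{thm}\label{thm:vk}
We have $6\alpha T-21\alpha-15\le h^{-2}\inf I_h^{\mathrm{vK}}\le6\alpha T$.
\end{thm}

\begin{proof}
Write $u=r(U_1e_r+U_2e_\theta)$ and $v=rV$. In this proof $s=\theta$, and $S$ is the von K\'arm\'an strain:
\[
S_{11}=2(U_1+\dot U_1)+(V+\dot V)^2,\quad S_{12}=U_1'+\dot U_2+(V+\dot V)V',\quad S_{22}=2(U_1+U_2')+V'^2-\frac\alpha\pi .
\]
The rescaled energy is \eqref{eq:cyl} with $V$ in place of $\gamma$. For the upper bound, take $V=a\cos2\theta$ with $3\pi a^2=2\alpha$, $U_1=-V^2/2$ and $2U_2'=V^2-V'^2+\alpha/\pi$. The last expression has mean zero, so $U_2=U_2(\theta)$ is periodic. Then $S=0$, and the energy is $9\pi a^2T=6\alpha T$.

For the lower bound we cut off the stress $3D^2G=3r^{-2}(e_r\otimes e_r-e_\theta\otimes e_\theta)$, keeping it divergence free. Let
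\[
\psi(t)=\min\{t,1\}\bigl(1-e^{(t-T)/3}\bigr),\qquad \chi=\psi-\dot\psi .
\]
Then $\psi(0)=\psi(T)=0$, $0\le\psi\le1$, $-1\le\chi\le1-\frac23e^{t-T}$ and $\int_0^T\chi\ge T-\frac72$. Young's inequality gives
\[
e^{2t}|S|^2\ge3\psi S_{11}-3\chi S_{22}-\tfrac92e^{-2t}.
\]
The terms containing $u$ add up to $6\partial_t(\psi U_1)-6\chi U_2'$, which integrates to zero. Hence $h^{-2}I^{\mathrm{vK}}_h\ge6\alpha(T-\frac72)-\frac{9\pi}2+Q$, where
\[
Q=\iint 2\dot V'^2+(V''+V+\dot V)^2+3\psi(V+\dot V)^2-3\chi V'^2 .
\]
It suffices to prove $Q\ge0$ for a single real Fourier mode, of order $k$ and with coefficient $a(t)$. This is clear for $k=0$. For $k\ge1$ put $m=k^2-1$. Since $\int\psi(a+\dot a)^2=\int(\chi a^2+\psi\dot a^2)$, the mode contributes at least $\pi$ times
\[
\int_0^T\bigl(2k^2\dot a^2+m(m-3\chi)a^2\bigr)\dif t-m\bigl(a(T)^2-a(0)^2\bigr).
\]
This is nonnegative for $k=1$. It is also nonnegative for $k\ge2$, because then $m-3\chi\ge2e^{t-T}$, while
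\[
a(T)^2-a(0)^2\le\bigl[e^{t-T}a^2\bigr]_0^T\le\int_0^T\bigl(2e^{t-T}a^2+\dot a^2\bigr)\dif t .\qedhere
\]
\end{proof}

We return to the nonlinear energy. In the rest of this section the target may be any $\R^m$. Define
\begin{gather*}
b(t)=\|\gamma''+\gamma\|^2,\qquad d(t)=2\|\dot\gamma\|^2+2\|\dot\gamma'\|^2+\|\ddot\gamma\|^2+e^{2t}\|S\|^2,\\
B(t)=\|\dot\gamma\|^2+\|\gamma\|^2-\|\gamma'\|^2 .
\end{gather*}
Expanding the squares in \eqref{eq:cyl} and integrating by parts, we get
\begin{equation}\label{eq:split}
\I(\gamma;t_1,t_2)=\int_{t_1}^{t_2}(b+d)\dif t+B(t_2)-B(t_1).
\end{equation}
We say that $\gamma$ is \emph{normalized} if $e^t\gamma$ has mean zero on $(0,1)\times\T$. This can always be arranged by translating $y$.

\begin{lem}\label{lem:radial}
Let $\gamma$ be normalized, and set $w=1-|\gamma|^2$ and $Y=\int_0^Td$. For $1\le t\le T$,
\begin{equation}\label{eq:w}
w(t)=\int_0^te^{\tau-t}|\dot\gamma(\tau)|^2\dif\tau+e^{-t}R(t),\qquad\text{where}\quad\|R(t)\|_{L^1(\T)}\le C\int_0^t(1+d).
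\end{equation}
Moreover,
\begin{equation}\label{eq:bdry}
\|\gamma(0)\|^2+\|\dot\gamma(0)\|^2+\|\gamma(T)\|^2+\|\gamma'(T)\|^2\le C(1+Y^{3/4}).
\end{equation}
In particular, $B(T)-B(0)\ge-C(1+Y^{3/4})$.
\end{lem}

\begin{proof}
Let $Y_0=\int_0^1d$. The gradient of $e^t\gamma$ in $(t,s)$ has squared norm $e^{2t}(2+\operatorname{tr}S)$. By Poincar\'e's inequality, $\|\gamma\|^2_{H^1((0,1)\times\T)}\le C(1+Y_0^{1/2})$. Applying
\[
\|\phi(0)\|^2\le\int_0^1\bigl(\|\phi\|^2+2\|\phi\|\|\dot\phi\|\bigr)\dif t
\]
to $\phi=\gamma$ and $\phi=\dot\gamma$ gives $\|\gamma(0)\|^2+\|\dot\gamma(0)\|^2\le C(1+Y_0^{3/4})$. The same argument on $(T-1,T)$ bounds $\|\gamma'(T)\|^2$, since $|\gamma'|^2=1+S_{22}$.

The first equation in \eqref{eq:strain} reads
\begin{equation}\label{eq:wode}
\dot w+w=|\dot\gamma|^2-S_{11}.
\end{equation}
Thus the identity in \eqref{eq:w} holds with $R(t)=w(0)-\int_0^te^\tau S_{11}\dif\tau$, and
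\[
\|R(t)\|_{L^1}\le C(1+Y_0^{3/4})+C\int_0^td^{1/2}.
\]
This implies the bound in \eqref{eq:w}. It also gives $\|\gamma(T)\|^2\le L+e^{-T}\|R(T)\|_{L^1}\le C(1+Y^{3/4})$.
\end{proof}

Let $\omega=2\pi/L$, and expand a closed curve as $\gamma=\sum_j\hat\gamma_je^{ij\omega s}$. Suppose that $0\le z_1\le z_2$, and that $\hat\gamma_j=0$ whenever $z_1<j^2\omega^2<z_2$. Then $\sum_j(j^2\omega^2-z_1)(j^2\omega^2-z_2)|\hat\gamma_j|^2\ge0$, which by Parseval's identity means
\begin{equation}\label{eq:fourier}
\|\gamma''+\gamma\|^2+(z_1z_2-1)\int_\T(|\gamma|^2-1)-(z_1+z_2-2)\int_\T(|\gamma'|^2-1)\ge L(1-z_1)(z_2-1).
\end{equation}
For $k=\lfloor L/2\pi\rfloor$, $z_1=k^2\omega^2$ and $z_2=(k+1)^2\omega^2$, this holds for every curve. We denote the right hand side for this choice by $\Lambda_0(L)$. In particular, $\Lambda\ge\Lambda_0$.

\begin{thm}\label{thm:codim}
For maps into $\R^m$ with $m\ge4$, we have $\Lambda_0T-C\le h^{-2}\min I_h\le\Lambda_0T$.
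\end{thm}

\begin{proof}
Integrate \eqref{eq:fourier} in $t$ and substitute \eqref{eq:wode}. Since $\iint|S|\le CY^{1/2}$, \eqref{eq:bdry} gives
\[
\int_0^Tb\ge\Lambda_0T+(z_1z_2-1)\int_0^T\|\dot\gamma\|^2-C(1+Y^{3/4})\ge\Lambda_0T-\frac Y2-C(1+Y^{3/4}).
\]
The lower bound now follows from \eqref{eq:split}. For the upper bound take $\gamma=(a_1e^{ik\omega s},a_2e^{i(k+1)\omega s})$ with $a_1^2+a_2^2=z_1a_1^2+z_2a_2^2=1$. Then $S=0$, and \eqref{eq:fourier} is an equality.
\end{proof}

\begin{remark}
For $L=2\pi\sqrt{k(k+1)}$, the cone in this proof is congruent to the Schoen--Wolfson cone $C_{k,k+1}$ studied in \cite{GLO}.
\end{remark}

\section{Reduction to an estimate at a single scale}\label{s:reduction}

From now on the target is $\R^3$. We split $b+d-\Lambda=P-f$ into a surplus and a deficit,
\[
P=(b-\Lambda)_++d,\qquad f=(\Lambda-b)_+\le\Lambda .
\]
The surplus near the scale $a\in[0,T]$ is measured by
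\[
\Sigma(a)=e^{-a/2}+\int_0^Te^{-|t-a|/2}P(t)\dif t .
\]
The next two propositions are proved in Section~\ref{s:blowup}.

\begin{prop}\label{prop:key}
For every $\eps>0$ there is an integer $N\ge1$, depending only on $\eps$ and $L$, such that every normalized $\gamma$ satisfies
\[
\int_a^{a+1}f\dif t\le\eps\,\Sigma(a)\qquad\text{whenever }N\le a\le T-N .
\]
\end{prop}

\begin{prop}\label{prop:blowup}
Let $\gamma_j$ be normalized maps on $(0,T_j)\times\T$, and let $a_j\to\infty$.
\begin{enumerate}
\item[(a)] Suppose that $T_j-a_j\to\infty$ and that $\Sigma_j(a_j)$ is bounded. Then a subsequence of $\gamma_j(a_j+\cdot,\cdot)$ converges weakly in $H^2((-\ell,\ell)\times\T)$, for every $\ell$, to an admissible curve independent of $t$.
\item[(b)] Suppose that $a_j=T_j$ and that $\int_0^{T_j}P_j$ is bounded. Then the same holds on $(-\ell,0)\times\T$, and the limit is an optimal curve.
\end{enumerate}
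\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:key} and~\ref{prop:blowup}]
Minimizers exist by the direct method. Set $m(T)=\min\I(\,\cdot\,;0,T)-\Lambda T$. Testing with an optimal cone shows that $m\le0$.

Let $\gamma$ be normalized, and put $X=\int_0^TP\ge Y$. If $T\ge2N$, summing Proposition~\ref{prop:key} over the integers $a\in[N,T-N]$ gives
\begin{equation}\label{eq:sum}
\int_N^{T-N}f\le6\eps(1+X).
\end{equation}
Take $\eps=\frac1{12}$ and use $f\le\Lambda$ on the remaining set, which has length at most $2N$. Then \eqref{eq:split} and Lemma~\ref{lem:radial} yield, for all $T\ge1$,
\begin{equation}\label{eq:coercive}
\I(\gamma;0,T)-\Lambda T\ge\tfrac12X-C(1+X^{3/4})\ge\tfrac14X-C .
\end{equation}
Hence $m$ is bounded. For a sequence $y_j$ as in the theorem, \eqref{eq:coercive} shows that $X_j$ is bounded. This bounds the stretching energy, and Proposition~\ref{prop:blowup}(b) gives the convergence.

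It remains to show that $m$ has a limit. Choose $a_j\to\infty$ with $m(a_j)\to\limsup m$, and then $T_j$ with $T_j-a_j\to\infty$ and $m(T_j)\to\liminf m$. Let $\gamma_j$ be a normalized minimizer on $(0,T_j)\times\T$. Its restriction is a competitor on $(0,a_j)\times\T$, so by \eqref{eq:split},
\[
m(T_j)\ge m(a_j)-\int_{a_j}^{T_j}f_j+B_j(T_j)-B_j(a_j).
\]
Since $X_j$ is bounded, we may pass to a subsequence for which Proposition~\ref{prop:blowup}(a) holds at $a_j$ and (b) holds at $T_j$. The quantity $B$ vanishes on admissible curves, and the trace operator from $H^1$ to $L^2(\T)$ is compact. Thus both boundary terms tend to zero.

Now fix $\eps>0$ and the corresponding $N$. For large $j$, \eqref{eq:sum} gives $\int_{a_j}^{T_j-N}f_j\le C\eps$. On the last interval of length $N$, the translated maps converge strongly in $H^1$ to an admissible curve. By Proposition~\ref{prop:penalty} below, $\int_{T_j-N}^{T_j}f_j\to0$. As $\eps$ is arbitrary, $\liminf m\ge\limsup m$.
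\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3d}]
We use the following result of Friesecke, James and M\"uller \cite[Theorems 4.1 and 6.1]{FJM}. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $u_\eta$ be maps on $\Omega\times(-\frac\eta2,\frac\eta2)$ with $\int W(Du_\eta)\le C\eta^3$ as $\eta\to0$. Then, along a subsequence and after rescaling the thickness to one, the gradients converge in $L^2$ to $(Dy\,|\,\nu)$, where $y$ is an $H^2$ isometric immersion with normal $\nu$. Moreover, for isotropic $W$,
\[
\liminf\eta^{-3}\int W(Du_\eta)\ge D\int_\Omega|D^2y|^2 .
\]

Fix $T_0\ge1$, and let $e(\eta)$ be the infimum of $\eta^{-3}\int W$ on $M_{e^{-T_0}}\times(-\frac\eta2,\frac\eta2)$. Apply the compactness statement on overlapping planar sectors, and the lower bound on disjoint ones. The limit is an isometric immersion of $M_{e^{-T_0}}$, so \eqref{eq:coercive} gives
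\[
\liminf_{\eta\to0}e(\eta)\ge D(\Lambda T_0-C).
\]
The sheet $M_h$ contains $\lfloor T/T_0\rfloor$ disjoint annuli of this shape, with outer radii $\rho=e^{-iT_0}$. By scaling, each carries energy at least $h^3e(h/\rho)$. The ratio $h/\rho$ exceeds a given threshold for only a bounded number of them. Letting $h\to0$ and then $T_0\to\infty$ proves the lower bound.

For the upper bound, let $\gamma$ be an optimal curve, which is smooth by Lemma~\ref{lem:monodromy}. With $n=\gamma\times\gamma'$ and $\vartheta=\lambda/(2\mu+\lambda)$, set
\[
u=r\gamma+\Bigl(x_3+\frac{\vartheta\kappa x_3^2}{2r}\Bigr)n .
\]
Up to a rotation, $\mathrm{d}u=\Id+\frac{\kappa x_3}r\operatorname{diag}(0,-1,\vartheta)+O(x_3^2/r^2)$. Thus $W(\mathrm{d}u)$ is bounded, and it equals $(12D\kappa^2+o(1))x_3^2/r^2$ as $x_3/r\to0$. Integrating gives the claim.
\end{proof}

\section{Minimizers of the bending energy of curves}\label{s:curves}

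The goal of this section is the following replacement for \eqref{eq:fourier}. It has the sharp constant $\Lambda$, and in exchange the signs of the multipliers depend on the curve.

\begin{prop}\label{prop:penalty}
There is $\beta=\beta(L)$ such that every $\gamma\in H^2(\T,\R^3)$ satisfies
\[
\|\gamma''+\gamma\|^2+\beta\,p(\gamma)\ge\Lambda,\qquad\text{where}\quad p(\gamma)=\int_\T\bigl||\gamma|^2-1\bigr|+\bigl||\gamma'|^2-1\bigr|\dif s .
\]
\end{prop}

We first express \eqref{eq:Lambda} in terms of the curvature. Let $K_i$ be the matrix of $x\mapsto e_i\times x$. For $k\in L^2(0,L)$, solve
\[
\Phi'=\Phi(K_3+kK_1),\qquad\Phi(0)=\Id ,
\]
and put $\M(k)=\Phi(L)\in\mathrm{SO}(3)$. The columns of $\Phi$ are $\gamma$, $\gamma'$ and $\gamma\times\gamma'$, where $\gamma$ is a unit speed spherical arc with geodesic curvature $k$. Hence $\Lambda=\min\{\|k\|^2:\M(k)=\Id\}$. The constraint set is nonempty, as it contains multiply covered small circles. The minimum is attained because $\M$ is weakly sequentially continuous, by the Arzel\`a--Ascoli theorem.

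If $\Phi_i'=\Phi_i\Omega_i$ with $\Omega_i$ skew and $\Phi_i(0)=\Id$, then $(\Phi_1\Phi_2^{\mathsf T})'=\Phi_1(\Omega_1-\Omega_2)\Phi_2^{\mathsf T}$. In the operator norm, this gives
\begin{equation}\label{eq:duhamel}
|\Phi_1(L)-\Phi_2(L)|\le\|\Omega_1-\Omega_2\|_{L^1}.
\end{equation}

\begin{lem}\label{lem:monodromy}
Every optimal curve is real analytic and satisfies $\kappa=c\cdot\gamma$ for some $c\in\R^3$. Its curvature has finitely many zeros. Moreover, there is $\beta_0>0$ such that
\begin{equation}\label{eq:mono}
\|k\|^2+\beta_0|\M(k)-\Id|\ge\Lambda\qquad\text{for all }k\in L^2(0,L).
\end{equation}
\end{lem}

\begin{proof}
The map $\M$ is smooth. By the identity preceding \eqref{eq:duhamel}, $D\M(k)[\phi]\,\M(k)^{\mathsf T}$ is the cross product with $\int_0^L\phi\gamma\dif s$. So $\M$ is a submersion at $k$ unless $\gamma$ lies on a great circle, that is, unless $k=0$. Since $L\notin2\pi\Z$, minimizers are nonzero, and the Lagrange multiplier rule gives $\kappa=c\cdot\gamma$. Thus $\gamma$ solves the analytic equation $\gamma''+\gamma=(c\cdot\gamma)\,\gamma\times\gamma'$. This proves the assertions on optimal curves.

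If \eqref{eq:mono} fails for every $\beta_0$, there are $k_j$ with $\|k_j\|^2+j|\M(k_j)-\Id|<\Lambda$. A subsequence converges weakly to some $k$ with $\M(k)=\Id$. Then $\|k\|^2\ge\Lambda$, so the convergence is strong and $k\ne0$. By the implicit function theorem, for large $j$ there are $\tilde k_j$ with $\M(\tilde k_j)=\Id$ and $\|\tilde k_j-k_j\|\le C|\M(k_j)-\Id|$. Hence $\Lambda\le\|\tilde k_j\|^2\le\|k_j\|^2+C|\M(k_j)-\Id|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:penalty}]
Suppose that $\|\gamma_j''+\gamma_j\|^2+jp(\gamma_j)<\Lambda$. Then $\gamma_j$ is bounded in $H^2$, and a subsequence converges in $C^1$ to an admissible curve. We take $j$ large and drop the index.

Write $\gamma=\rho\zeta$ with $\rho=|\gamma|$, and $\zeta'=v\tau$ with $v=|\zeta'|$. The functions $\rho-1$, $\rho'$ and $v-1$ are uniformly small. The periodic frame $\Phi=(\zeta,\tau,\zeta\times\tau)$ solves $\Phi'=\Phi(vK_3+kK_1)$ for some $k\in L^2$. Taking the components of $\gamma''+\gamma$ along $\zeta$ and $\zeta\times\tau$, we find
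\begin{equation}\label{eq:components}
\|\gamma''+\gamma\|^2\ge\|\rho''+\rho(1-v^2)\|^2+\int_\T\rho^2v^2k^2 .
\end{equation}
Put $q=p(\gamma)+\|\rho'\|^2$. Since $\rho^2v^2=|\gamma'|^2-\rho'^2$, we have
\[
\|\rho^2v^2-1\|_{L^1}+\|v-1\|_{L^1}\le Cq .
\]
In particular, the first term on the right of \eqref{eq:components} is at least $\frac12\|\rho''\|^2-Cq$.

For the second term, let $\bar k=k\mathbf 1_{\{|k|\le2\beta_0\}}$. As $\rho^2v^2\ge\frac12$,
\[
\int_\T\rho^2v^2k^2\ge\|\bar k\|^2-Cq+\beta_0\|k-\bar k\|_{L^1}.
\]
By the periodicity of $\Phi$ and \eqref{eq:duhamel}, $|\M(\bar k)-\Id|\le\|v-1\|_{L^1}+\|k-\bar k\|_{L^1}$. So \eqref{eq:mono} shows that the second term is at least $\Lambda-Cq$. Altogether,
\[
\|\gamma''+\gamma\|^2\ge\Lambda+\tfrac12\|\rho''\|^2-C\|\rho'\|^2-Cp(\gamma).
\]
Finally, $\|\rho'\|^2\le\|\rho-1\|\|\rho''\|$ and $\|\rho-1\|^2\le p(\gamma)$. Young's inequality gives $\|\gamma''+\gamma\|^2\ge\Lambda-Cp(\gamma)$, with $C$ independent of $j$. This is a contradiction for large $j$.
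\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saddle}]
We first construct a competitor from four circular arcs. By continuity, there is $\delta\in(0,\frac\pi2)$ with $L=(2\pi+4\delta)/\sqrt{1+\sin\delta}$. Let $k_0^2=\sin\delta$, and let $k$ take the values $k_0,-k_0,k_0,-k_0$ on consecutive intervals of length $L/4$. These arcs contribute rotations by the angle $\phi=\frac\pi2+\delta$ about the axes $(\pm k_0,0,1)$. The product of the two corresponding unit quaternions has real part $1-2\sin^2(\phi/2)/(1+k_0^2)=0$. It therefore represents a half turn, and $\M(k)=\Id$. Hence $\Lambda\le L\sin\delta$.

With $x=2\delta/\pi\in(0,1)$, we have
\[
1-\omega^2=1-\frac{1+\sin\delta}{(1+x)^2}\ge\frac{x\,(2-\frac\pi2+x)}{(1+x)^2}\ge\frac{\pi x}{10}=\frac\delta5 .
\]
Here we used $2-\frac\pi2+x\ge\frac\pi{10}(1+x)^2$, which holds at $x=0$ and $x=1$, and in between by convexity. Thus
\begin{equation}\label{eq:upper}
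\Lambda<L\qquad\text{and}\qquad\Lambda\le5L(1-\omega^2).
\end{equation}

Let $\gamma$ be optimal. By Miura's inequality \cite{Mi}, a closed unit speed $H^2$ curve of length $L$ in $\R^n$ with a self-intersection has $L\|\gamma''\|^2\ge4\varpi^*$, where $\varpi^*=28.109\ldots$. In our case $L\|\gamma''\|^2=L(L+\Lambda)<2L^2<108$, so $\gamma$ is embedded.

Suppose that $\kappa=c\cdot\gamma$ has no zero. Then $\gamma$ lies in an open hemisphere. Its central projection is an embedded plane curve without inflection points, hence convex. Crofton's formula then gives $L\le2\pi$, which is false. So $\kappa$ has a zero.

With $n=\gamma\times\gamma'$, we have $\kappa''=-\kappa+\kappa\,c\cdot n$ and $(c\cdot n)'=-\kappa\kappa'$. This gives the classical elastica equation $\kappa''+\frac12\kappa^3+a\kappa=0$ for a constant $a$, cf.~\cite{LS}. Its nontrivial solutions with a zero are $\operatorname{cn}$ functions. They satisfy $\kappa(s+\ell)=-\kappa(s)$, where $\ell$ is the distance between consecutive zeros, and they have one critical point between such zeros. Hence $L=2q\ell$ for an integer $q$, the number of periods. The four vertex theorem, transferred to the sphere by stereographic projection, gives $q\ge2$.

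Suppose that $q\ge3$. Since $\gamma(\cdot+\ell)$ has curvature $-\kappa$, it equals $O\gamma$ for some $O\in\mathrm O(3)$. Thus $O\hat\gamma_j=e^{i\pi j/q}\hat\gamma_j$. The matrix $O$ has at most one eigenvalue in the open upper half-plane, so $\hat\gamma_1=0$ or $\hat\gamma_2=0$. As $\omega\ge\frac67$, \eqref{eq:fourier} gives, respectively,
\[
\Lambda\ge L(4\omega^2-1)>L\qquad\text{or}\qquad\Lambda\ge L(1-\omega^2)(9\omega^2-1)>5L(1-\omega^2).
\]
Both contradict \eqref{eq:upper}. Hence $q=2$.

Finally, $\Lambda(2\pi+\alpha)\ge\Lambda_0(2\pi+\alpha)=6\alpha+O(\alpha^2)$. The curve with latitude $a\cos2\theta$ at longitude $\theta$ has length $2\pi+\frac32\pi a^2+O(a^4)$ and energy $9\pi a^2+O(a^4)$, which gives the matching upper bound.
\end{proof}

\section{Blow-ups and proof of the estimate at a single scale}\label{s:blowup}

We will use the developability theorem of Pakzad \cite{Pa}; see also \cite{MP}. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $y\in H^2(\Omega,\R^3)$ an isometric immersion. Then $Dy$ is continuous in $\Omega$. Moreover, if $Z$ denotes the relatively closed set of points near which $Dy$ is not constant, each point of $Z$ lies on a segment with both ends on $\partial\Omega$ along which $Dy$ is constant.

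For an arbitrary domain $\Omega$ and $y\in H^2_{\mathrm{loc}}$, exhaust $\Omega$ by smooth bounded domains and take a limit of the directions. We find that each point of $Z$ lies on a \emph{ruling}: a component of the intersection of a line with $\Omega$, along which $Dy$ is constant.

\begin{lem}\label{lem:rigid}
Let $T_*\in\{0,\infty\}$, and let $\gamma\in H^2_{\mathrm{loc}}((-\infty,T_*)\times\T,\R^3)$ satisfy $S=0$ and $|\gamma|\le1$.
\begin{enumerate}
\item[(a)] If $T_*=\infty$ and $\int_0^t(b+d)=o(e^t)$ as $t\to\infty$, then $\gamma$ is an admissible curve independent of $t$.
\item[(b)] If $T_*=0$ and $\int_{-\infty}^0P<\infty$, then $\gamma$ is an optimal curve independent of $t$.
\end{enumerate}
\end{lem}

\begin{proof}
With $r=e^t$, the map $y=r\gamma$ is an isometric immersion of the punctured cone. It suffices to show that $Dy$ is constant on every ray $\{s=\mathrm{const}\}$. Indeed, $y$ is then affine on each ray, and $|y|\le r$ forces $\gamma$ to be independent of $t$. By \eqref{eq:strain} it is admissible, and in case (b) it has $b\le\Lambda$.

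Suppose that $Dy$ is not constant on the ray $s=s_0$. This ray then contains a point $z\in Z$. Lift $y$ to the sector $|s-s_0|<\pi$ of the universal cover, which is a slit plane in case (a) and a slit disk in case (b). A ruling $\Gamma$ through $z$ cannot be radial. It is therefore a full line in case (a) and a full chord in case (b), and it misses the origin. Let $F$ be the value of $Dy$ on $\Gamma$.

(a) Let $H$ be the open half-plane with $\Gamma\subset H$ and $0\in\partial H$. There is $z'\in Z\cap H$ with $Dy(z')\ne F$. Otherwise, each level set $\{Dy=F'\}$ with $F'\ne F$ would be open and closed in $H$, hence empty, and $Dy$ would be constant on $H$. A ruling through $z'$ in $H$ cannot meet $\Gamma$, so it is a line parallel to $\Gamma$.

The integral of $|D^2y|^2$ over almost every perpendicular segment between these two lines is bounded below by a positive constant. The lift has bounded multiplicity, so the bending energy in $\{1<r<e^t\}$ is at least $ce^t$ for large $t$. But by \eqref{eq:cyl} it is at most $2\int_0^t(b+d)$, a contradiction.

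(b) Choose $t_j\to-\infty$ with $P(t_j)\to0$, avoiding a null set of exceptional slices. Along a subsequence, $\dot\gamma(t_j)\to0$ uniformly, and $\gamma(t_j)\to\gamma_*$ weakly in $H^2(\T)$ and in $C^1$. The curve $\gamma_*$ is admissible with energy at most $\Lambda$, so it is optimal. Let $\nu=(\gamma+\dot\gamma)\times\gamma'$ be the normal of $y$, and let $n_*=\gamma_*\times\gamma_*'$. Then $\nu(t_j,\cdot)\to n_*$ uniformly. Moreover, $|\dot\nu|\le|\dot\gamma+\ddot\gamma|+|\dot\gamma'|$ is square integrable on $(-\infty,0)\times\T$. Hence, for almost every $s$,
\begin{equation}\label{eq:rays}
\nu(t_j+\cdot,s)\to n_*(s)\quad\text{locally uniformly on }\R .
\end{equation}

Let $J=(s_-,s_+)$ be the interval of angles subtended by $\Gamma$, so that $s_+-s_-<\pi$, and let $\nu_\Gamma$ be the normal along $\Gamma$. Since $n_*'=-\kappa\gamma_*'$, Lemma~\ref{lem:monodromy} shows that $n_*$ is injective on a subinterval of $J$. So we can choose $s_1<s_2$ in $J$ that satisfy \eqref{eq:rays} and
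\begin{equation}\label{eq:distinct}
n_*(s_1)\ne n_*(s_2),\qquad n_*(s_1)\ne\nu_\Gamma .
\end{equation}
For large $j$, the arc $\{t_j\}\times[s_1,s_2]$ lies inside the triangle spanned by $\Gamma$ and the origin, and $\nu$ is not constant on it. Let $z_j$ be its first point in $Z$. Then $\nu(z_j)=\nu(t_j,s_1)\ne\nu_\Gamma$.

A ruling through $z_j$ therefore misses $\Gamma$, and so it crosses the triangle from one radial side to the other. Along it, $1/r$ is a combination of $\sin(s-s_-)$ and $\sin(s_+-s)$ with nonnegative coefficients. Hence it meets the ray $s=s_2$ at some $t_j'$ with $t_j'-t_j$ bounded. Thus $\nu(t_j,s_1)=\nu(t_j',s_2)$, which contradicts \eqref{eq:rays} and \eqref{eq:distinct}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Translate $t$ so that $a_j$ becomes $0$, and write $\Sigma_j=\Sigma_j(a_j)$. This sequence is bounded in both cases. Fix $\ell$, and work on the part of the translated cylinder where $|t|\le\ell$.

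For large $j$, the integral of $1+d_j$ up to any such $t$ is at most
\[
a_j+\ell+e^{a_j/2}\Sigma_j\le(a_j+\ell+1)e^{a_j/2}\Sigma_j .
\]
So \eqref{eq:w} becomes
\begin{equation}\label{eq:wj}
w_j(t)=\int_{-a_j}^te^{\tau-t}|\dot\gamma_j(\tau)|^2\dif\tau+o(\Sigma_j)\quad\text{in }L^1(\T),\text{ uniformly for }|t|\le\ell .
\end{equation}
Using $\Sigma_j\ge e^{-a_j/2}$ again, we also have
\begin{equation}\label{eq:Sj}
\|S_j\|_{L^2(\{|t|\le\ell\})}\le C_\ell\,e^{-a_j}\Sigma_j^{1/2}=o(\Sigma_j).
\end{equation}

By \eqref{eq:wj}, $(|\gamma_j|^2-1)_+\to0$ in $L^1$. Together with the bound on $\int(b_j+d_j)$, this shows that $\gamma_j$ is bounded in $H^2$ on $\{|t|\le\ell\}$. A diagonal subsequence converges weakly in $H^2$ and strongly in $H^1$ on each such set. The limit has $|\gamma|\le1$ and, by \eqref{eq:Sj}, $S=0$.

The integrals of $b$, of $(b-\Lambda)_+$ and of the first three terms of $d$ are convex in $\gamma$, hence weakly lower semicontinuous. In case (a) the limit therefore satisfies $\int_0^t(b+d)\le\Lambda t+Ce^{t/2}$. In case (b) it satisfies $\int_{-\infty}^0P<\infty$. Lemma~\ref{lem:rigid} completes the proof.
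\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that the statement fails for some $\eps>0$. Then there are normalized maps $\gamma_j$ and scales $a_j\to\infty$ with $T_j-a_j\to\infty$ such that, after translating $a_j$ to $0$,
\begin{equation}\label{eq:contra}
\eps\Sigma_j<\int_0^1f_j\le\beta\int_0^1\!\!\int_\T\bigl(|w_j|+|S_j|\bigr).
\end{equation}
The second inequality is Proposition~\ref{prop:penalty}. Since $f_j\le\Lambda$, the sequence $\Sigma_j$ is bounded. By Proposition~\ref{prop:blowup}(a), we may assume that $\gamma_j$ converges to an admissible curve $\gamma_*$, weakly in $H^2_{\mathrm{loc}}$ and strongly in $H^1_{\mathrm{loc}}$. The right hand side of \eqref{eq:contra} then tends to zero, so $\Sigma_j\to0$. In particular $\int_0^1(b_j-\Lambda)_+\to0$, and by lower semicontinuity $\gamma_*$ is optimal.

We now linearize. The fields $\xi_j=\Sigma_j^{-1/2}\dot\gamma_j$ satisfy
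\begin{equation}\label{eq:xi}
\int e^{-|t|/2}\bigl(\|\xi_j\|^2+\|\xi_j'\|^2+\|\dot\xi_j\|^2\bigr)\dif t\le1 .
\end{equation}
Along a subsequence, $\xi_j\to\xi$ weakly in $H^1_{\mathrm{loc}}(\R\times\T)$ and strongly in $L^2_{\mathrm{loc}}$. From \eqref{eq:strain} we have the identities
\[
2\gamma_j\cdot\dot\gamma_j=-\dot w_j,\qquad
2\gamma_j'\cdot\dot\gamma_j=2(S_j)_{12}+w_j',\qquad
2\gamma_j'\cdot\dot\gamma_j'=\partial_t(S_j)_{22}.
\]
By \eqref{eq:wj}, \eqref{eq:Sj} and \eqref{eq:xi}, both $w_j$ and $S_j$ are $O(\Sigma_j)$ in $L^1_{\mathrm{loc}}$. Dividing by $\Sigma_j^{1/2}$ and passing to the limit in the sense of distributions, we get
\[
\gamma_*\cdot\xi=0,\qquad\gamma_*'\cdot\xi=0,\qquad\gamma_*'\cdot\xi'=0 .
\]
Differentiating the second equation and using the third gives $\gamma_*''\cdot\xi=0$. By Lemma~\ref{lem:monodromy}, $\det(\gamma_*,\gamma_*',\gamma_*'')=\kappa$ vanishes at only finitely many points. Therefore $\xi=0$.

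For every $\ell>0$, \eqref{eq:xi} gives $\int_{-a_j}^{-\ell}e^\tau\|\xi_j\|^2\dif\tau\le e^{-\ell/2}$. Since $\xi_j\to0$ in $L^2_{\mathrm{loc}}$, it follows that
\[
\int_{-a_j}^1e^\tau\|\xi_j\|^2\dif\tau\to0 .
\]
By \eqref{eq:wj} and \eqref{eq:Sj}, the right hand side of \eqref{eq:contra} is then $o(\Sigma_j)$. This contradiction proves the proposition.
\end{proof}

\end{document}
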